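# Thin expanding drops of an ideal fluid: global wellposedness in Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a bounded drop of inviscid, incompressible, irrotational fluid in vacuum, without surface tension, in any dimension $d\ge2$. We construct a scale invariant energy weighted by the pressure. If this energy is initially small, the solution exists for all time in Sobolev spaces and its boundary never touches itself. The energy requires neither a lower bound on the Taylor coefficient nor an upper bound on the curvature. We obtain open sets of global solutions concentrated near an arbitrary compact two-sided hypersurface, global solutions with angled crests, and the nonlinear stability of flattening Dirichlet ellipsoids in finite regularity.

## 1. Introduction

Let a fluid of density one occupy a bounded connected domain $\Omega_t\subset\mathbb R^d$, $d\ge 2$, surrounded by vacuum. With $D_t=\partial_t+v\cdot\nabla$, its velocity and pressure satisfy

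$$D_tv=-\nabla P,\qquad \operatorname{div}v=0,\qquad \operatorname{curl}v=0\qquad\text{in }\Omega_t, \tag{1.1}$$

together with

$$P=0\ \text{ on }\partial\Omega_t,\qquad D_t\text{ is tangent to the moving boundary.}\tag{1.2}$$

A constant gravitational field is removed by passing to a freely falling frame.

The local theory goes back to Wu [24], Christodoulou and Lindblad [4], Lindblad [15] and Coutand and Shkoller [6]. We use the form given by Ifrim, Pineau, Tataru and Taylor [9]. Solutions can break down through a splash [3] or the collapse of a cavity [17]. For an unbounded ocean with gravity, small localized waves exist globally because they disperse [2, 7, 11, 25].

This mechanism is not available for a drop. Unless the motion is a translation, the pressure is positive and the diameter grows at least linearly (Sideris [21]). There are explicit global solutions, notably Dirichlet's ellipsoids; see [16, 22]. Pukhnachev [19] studied the linearization around the ellipse. For a compressible gas, global solutions near affine motions were constructed by Hadžić and Jang [8] and by Shkoller and Sideris [20], using expansion in every direction. An incompressible drop must instead become thin. We know of no published result giving an open set of Sobolev data for which (1.1)–(1.2) has a global solution. This is the problem we solve.

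The main obstacle is the Taylor sign condition $-\partial P/\partial n\ge c>0$. On a spreading drop it degenerates as $t\to\infty$, at different rates at different points, and the curvature of the rim is unbounded. A similar degeneracy occurs at an angled crest, where there is a local theory due to Kinsey and Wu [14] and Wu [26]; see also [5]. Building on [14], Agrawal [1] treated smooth interfaces of very large curvature. He weights each derivative by the Taylor coefficient and follows the scaling which dilates space and fixes time. His lifespan then depends only on the weighted energy.

We apply this idea to a degeneracy that develops in infinite time. Our energy $\mathcal E(t)$ has the following features.

1. Its weight is the pressure, which extends the Taylor weight into the fluid. No conformal map is needed, so the dimension is arbitrary.
2. It is invariant under independent dilations of space and time.
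3. If it is small at one time, it decays afterwards.

Several other ideas are borrowed. Interior energies built from derivatives of $v$ and $P$ appear in [4]. Weights whose power grows with the number of derivatives are standard for a gas in physical vacuum [10, 12]. Damping produced by taking many derivatives is used, for example, in [18]. The reduction of an estimate to a Liouville theorem follows Simon [23].

Section 2 fixes notation, and §3 states and discusses the results. We derive the differentiated equations in §4 and prove the a priori estimate in §5, using a Liouville theorem proved in §6. The main results are proved in §7. The appendix, §8, contains two geometric lemmas.

## 2. Notation and preliminaries

The initial time is $t=1$, and $X(\xi,t)$ is the flow of $v$ with $X(\xi,1)=\xi$. We write

$$S=\nabla v,\qquad \Pi=\nabla^2P,\qquad \kappa=d(d-1).$$

Tensors carry the Euclidean norm. For $j\ge1$, the tensor $\nabla^jv$ is symmetric, trace free, divergence free and harmonic. For a symmetric matrix $M$ and a tensor $T$, let $M\diamond T$ be the sum of the tensors obtained by applying $M$ to one index of $T$.

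The distance measured along paths in $\overline\Omega$ is $\operatorname{dist}_\Omega$. We call $\Omega$ *$K$-chord-arc* if $\operatorname{dist}_\Omega(x,x')\le K|x-x'|$ for all $x,x'\in\overline\Omega$.

The divergence of (1.1) gives $\Delta P=-|S|^2$. We always assume that $v$ is not constant. Then $P>0$ in $\Omega_t$, and $\nabla P\ne0$ on $\partial\Omega_t$ by Hopf's lemma. Since $D_tP$ vanishes on the boundary, we can define on $\overline\Omega_t$

$$\gamma=\frac{D_tP}{P},\qquad h=\big(t^2P+t^4|\nabla P|^2\big)^{1/2}>0 .$$

The function $h$ is the local length scale. Given $(x_0,t_0)$, put $h_0=h(x_0,t_0)$. The solution *normalized at* $(x_0,t_0)$ is

$$\frac{t_0}{h_0}\,v(x_0+h_0x,t_0t),\qquad \frac{t_0^2}{h_0^2}\,P(x_0+h_0x,t_0t).$$

It solves the same equations and has $h(0,1)=1$.

Let $r=r(d)$ be the constant of Lemma 8.1. The *cell* $\mathcal C_\lambda(x_0)$ is the component of $\overline\Omega_t\cap B(x_0,\lambda r h(x_0,t))$ which contains $x_0$.

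An *$H^s$ state* is a domain with embedded $H^s$ boundary together with a nonconstant, divergence free, curl free $v\in H^s(\Omega)$. We use the following consequence of the wellposedness theorem and the continuation criterion of [9].

**Theorem 2.1** ([9]). *Let $s>d/2+1$. Every $H^s$ state generates a unique local $H^s$ solution, which depends continuously on the state. The solution continues past a finite time provided that, up to that time:*

- *$|\nabla P|$ is bounded below on the boundary;*
- *$\|v\|_{W^{1,\infty}}$ and the principal curvatures of the boundary are bounded;*
- *every ball of some fixed radius centered on the boundary meets it in a connected set.*

## 3. Main results and discussion

### 3.1. Results

Consider the compact manifold of pairs of matrices

$$\mathcal M=\{(I-d\,n\otimes n,\ -\kappa\, n\otimes n):|n|=1\}.$$

With suprema taken over $\overline\Omega_t$, define

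$$\Theta(t)=\sup\operatorname{dist}\big((tS,t^2\Pi),\mathcal M\big),\qquad L(t)=\sup h\big(t|\nabla S|+t^2|\nabla\Pi|\big),$$

$$E_j(t)=\sup_{x_0}\frac{t^{2j+2}}{h(x_0,t)^{d+2}}\int_{\mathcal C_1(x_0)}e_j\,dx,\qquad e_j=P^j|\nabla^jv|^2+jP^{j-1}|\nabla^jP|^2 .$$

None of these quantities changes under normalization. For a large integer $k=k(d)$, fixed in §5, the energy is

$$\mathcal E=\Theta^2+L^2+E_k .$$

From now on $s\ge k+d+4$, so that $v$, $P$ and $D_tP$ are $C^{k+2}$ up to the boundary.

**Theorem 3.1.** *Let $d\ge2$ and $K\ge1$. There are $\epsilon_0,C>0$, depending only on $d$ and $K$, with the following property. Consider an $H^s$ state at $t=1$ whose domain is $K$-chord-arc and which satisfies $\mathcal E(1)\le\epsilon_0$. Then the $H^s$ solution of (1.1)–(1.2) exists for all $t\ge1$, and*

$$\mathcal E(t)\le C\,\mathcal E(1)/t,\tag{3.1}$$

$$C^{-1}t^{1-d}|\xi-\xi'|\le|X(\xi,t)-X(\xi',t)|\le Ct|\xi-\xi'|,\tag{3.2}$$

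$$C^{-1}P(\xi,1)\le t^{2d}P(X(\xi,t),t)\le CP(\xi,1).\tag{3.3}$$

*Moreover $X(\cdot,t)/t$ converges in $C^1(\overline\Omega_1)$ to a map whose differential has rank $d-1$ everywhere.*

**Properties.**

1. The hypotheses, with strict inequalities, define an open set of $H^s$ states. They do not bound the Sobolev norm, and they do not require closeness to a single explicit solution.
2. The constants do not depend on $\max h/\min h$. Thus the initial Taylor coefficient may be arbitrarily degenerate.
3. Every cell contains a point where $t^2P\gtrsim h^2$. Hence (3.3) gives $|\nabla P|=O(t^{-d-1})$, and the Taylor sign condition is not uniform in time.

We now exhibit data to which the theorem applies. Let $\Sigma\subset\mathbb R^d$ be a smooth, compact, connected, embedded hypersurface with a unit normal field $n$, with or without boundary. Let $\rho$ be smooth on $\Sigma$, positive in its interior, with $\rho=0$ and $\nabla\rho\neq0$ on $\partial\Sigma$. For $p=1,2$ put

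$$\Omega^{\epsilon,p}=\{y+zn(y):\ y\in\Sigma,\ z^2<\epsilon^2\rho(y)^p\}.$$

As initial velocity, take the gradient of the harmonic function equal to $|x|^2/2$ on $\partial\Omega^{\epsilon,p}$.

**Corollary 3.2.** *The following hold for all sufficiently small $\epsilon>0$.*

1. *For $p=1$, this state and all $H^s$ states in a neighborhood of it satisfy the hypotheses of Theorem 3.1.*
2. *For $p=2$ and $\partial\Sigma\ne\emptyset$, the drop has an angled crest along $\partial\Sigma$, and there is a global solution with these data. It is smooth inside the fluid, has $t|\nabla v|+t^2|\nabla^2P|$ bounded, and satisfies (3.2) and (3.3). The crest is never smoothed out: at all times $\nabla P=0$ on it, and no ball contained in the fluid touches it.*

Dirichlet's ellipsoids (see [16]) are the solutions with semi-axes $a_i(t)$ of constant product and

$$v_i=\frac{a_i'}{a_i}x_i,\qquad P=\frac\beta2\Big(1-\sum\frac{x_i^2}{a_i^2}\Big),\qquad a_i''=\frac{\beta}{a_i},\qquad \beta=\frac{\sum (a_i'/a_i)^2}{\sum a_i^{-2}}>0 .$$

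We call such a solution *flattening* if, at some time, $a_i'\ge0$ for $d-1$ indices $i$. When $d=2$ this always holds.

**Corollary 3.3.** *Every $H^s$ state sufficiently close to a flattening Dirichlet ellipsoid generates a solution which is global in forward time.*

**Remark 3.4.** Irrotationality is used throughout, and we make no claim about perturbations with vorticity. We do not optimize $k$, and $\epsilon_0$ comes from a compactness argument. We do not prove uniqueness in Corollary 3.2(2).

### 3.2. Discussion

**1) The model flows.** Write $x=(x',x_d)$. When $\mathcal E$ is small, the solution seen from a particle at the scale $h$ resembles, up to a change of frame,

$$v_*=\Big(\frac{x'}t,\frac{(1-d)x_d}t\Big),\qquad P_*=t^{-2d}p_*\big(x'/t,\ t^{d-1}x_d\big).\tag{3.4}$$

Here $p_*$ is a quadratic polynomial with Hessian $-\kappa\, \mathbf e_d\otimes \mathbf e_d$. The region $\{P_*>0\}$ is a slab or a parabolic cylinder, describing the face or the rim of the drop respectively. Parabolic free surface flows go back to John [13].

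**2) Damping at top order.** In $t\frac d{dt}E_k$, the weight $P^k$ contributes the rate $-2dk$, and the power of $t$ contributes $2k$. A crude bound for the compression of the fluid gives $2(d-1)k$, which cancels these exactly. Because $\nabla^kv$ is trace free, the last rate improves to $2(d-2)k$. The remaining rate $-2k$ beats the errors caused by localization, which do not grow with $k$.

**3) Lower order terms.** These have large coefficients, and the damping does not absorb them. We control them by showing that the linearization around (3.4) has no ancient solution which could prevent their decay.

## 4. The quasilinear equations

Since $[D_t,\partial_i]=-S_{il}\partial_l$, differentiating (1.1) and $D_tP=\gamma P$ gives

$$\begin{gathered}D_tS=-S^2-\Pi,\qquad D_t\nabla P=\nabla(\gamma P)-S\nabla P,\\ D_t\Pi=\nabla^2(\gamma P)-S\Pi-\Pi S-\nabla P\cdot\nabla S.\end{gathered}\tag{4.1}$$

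For $f=\nabla S$ and $g=\nabla\Pi$, one more derivative gives

$$\begin{aligned}D_tf+S\diamond f&=-g,\\ D_tg+S\diamond g&=\nabla^3(\gamma P)-\nabla P\cdot\nabla f-\Pi\diamond f .\end{aligned}\tag{4.2}$$

These equations keep their form under any time dependent translation of the coordinates.

### 4.1. Equation for $\gamma$

Compare the trace of the last equation in (4.1) with $D_t\Delta P=-D_t|S|^2$. This yields

$$\Delta(\gamma P)=4S:\Pi+2\operatorname{tr}S^3=\gamma_0\Delta P,\qquad \gamma_0=-\frac{4S:\Pi+2\operatorname{tr}S^3}{|S|^2}.\tag{4.3}$$

The function $\gamma_0(S,\Pi)$ equals $-2d$ on $\mathcal M$.

A *monomial of order $j$* is a product of at most three factors $\nabla^{a_i}w_i$, where $w_i\in\{S,\Pi,\gamma\}$, at most one $w_i$ is $\gamma$, and $\sum a_i=j$.

Write (4.3) as $P\Delta\gamma+2\nabla P\cdot\nabla\gamma=\gamma|S|^2+4S:\Pi+2\operatorname{tr}S^3$. Let $\Gamma=\nabla^j\gamma$ with $j\ge1$. Then

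$$P\Delta\Gamma+2\nabla P\cdot\nabla\Gamma+j\operatorname{Sym}(\nabla P\otimes\operatorname{div}\Gamma)=H_j,$$

where $H_j$ is a linear combination of monomials of order $j$. Since $\Delta\Gamma=\nabla\operatorname{div}\Gamma$, it follows that

$$2\,\Gamma\cdot\partial_l(P^{j+2}\partial_l\Gamma)+j\,\Gamma\cdot\nabla(P^{j+2}\operatorname{div}\Gamma)=(j+2)P^{j+1}\Gamma\cdot H_j .\tag{4.4}$$

### 4.2. Equation for the energy density

Let $V=\nabla^kv$ and $G=\nabla^kP$. By the Leibniz rule,

$$\begin{aligned}D_tV+S\diamond V&=-\nabla G+R_1,\\ D_tG+S\diamond G&=-\nabla P\cdot V+\gamma G+P\nabla^k\gamma+k\operatorname{Sym}(\nabla P\otimes\nabla^{k-1}\gamma)+R_2 .\end{aligned}$$

Here $R_1$ and $R_2$ are combinations of monomials of order $k-1$ and $k-2$ respectively. In both, $S$ and $\gamma$ carry at most $k-2$ derivatives, and $\Pi$ carries at most $k-3$. Using $\operatorname{div}V=0$, we obtain

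$$\begin{aligned}\tfrac12D_te_k={}&P^k\big(\tfrac k2\gamma|V|^2-V\cdot S\diamond V\big)+kP^{k-1}\big(\tfrac{k+1}2\gamma|G|^2-G\cdot S\diamond G\big)\\&-\operatorname{div}(P^kV\cdot G)+k\,G\cdot\nabla(P^k\nabla^{k-1}\gamma)\\&+P^kV\cdot R_1+kP^{k-1}G\cdot R_2 .\end{aligned}\tag{4.5}$$

The two highest derivatives of $\gamma$ have combined into a single gradient. This happens because the power of $P$ equals the number of derivatives.

## 5. Main a priori estimate

**Theorem 5.1.** *There are $k$, $\epsilon_1>0$ and $C$, depending only on $d$, such that every $H^s$ solution on $[1,T]$ with $\mathcal E(1)\le\epsilon_1$ satisfies $\mathcal E(t)\le C\mathcal E(1)/t$ on $[1,T]$.*

By Lemma 8.1, the cells, and hence $\mathcal E$, vary continuously with the state while $\Theta<1$. By a continuity argument we may therefore assume

$$\mathcal E(t)\le\eta^2\quad\text{on }[1,T],\tag{5.1}$$

with $\eta$ as small as we wish in terms of $d$ and $k$. We take $k=2m+d+2$, with an integer $m\ge d+6$ to be chosen. Constants denoted $C_d$ depend only on $d$. Other constants may also depend on $k$. Put

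$$N^2=L^2+\sum_{j=3}^{k-1}E_j .$$

### 5.1. Quantities controlled by the energy

All estimates in this subsection are written for the solution normalized at an arbitrary point $(x_0,t)$. Let $\|u\|_j$ be the supremum over $x_0$ of the normalized quantity $(\int_{\mathcal C_1}P^j|u|^2)^{1/2}$. By Lemma 8.1, replacing $\mathcal C_1$ by $\mathcal C_9$ costs a constant factor. For $E_k$ this factor is $C_d$, because the power of $h$ in its definition does not depend on $k$.

**1) Interior bounds.** *For $a\ge1$ and $\theta>0$,*

$$|\nabla^aS|+|\nabla^a\Pi|\le C_{a,\theta}L\quad\text{where }P\ge\theta.\tag{5.2}$$

*Proof.* Since $|\nabla P|\le2$ on the cell, the ball $B_x=B(x,cP(x))$ lies in the fluid, and $P\approx P(x)$ on it. Apply interior estimates on $B_x$, first to the harmonic tensor $\nabla S$ and then to $\Delta\nabla\Pi=-\nabla^3|S|^2$. ∎

**2) Interpolation.** *For every $\theta>0$,*

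$$N^2\le\theta E_k+C_\theta L^2 .\tag{5.3}$$

*In particular $N\lesssim\eta$.*

*Proof.* Cells of type (i) in Lemma 8.1 are covered by (5.2). In a cell of type (ii), use $P$ as the coordinate on each line parallel to $\omega$. Follow the line up to the height $x\cdot\omega=2r$, where $P\ge r/4$ and (5.2) applies. For $b\ge0$ and $0\le P_0<P_1\le4$, Hardy's inequality reads

$$\int_{P_0}^{P_1}P^b|u|^2\,dP\lesssim\int_{P_0}^{P_1}P^{b+2}|u'|^2\,dP+|u(P_1)|^2 .$$

It gives $\int_{\mathcal C_1}e_j/P\lesssim E_{j+1}+L^2$ for $3\le j<k$. Splitting the cell at $P=\theta$, we get $E_j\le C\theta E_{j+1}+C_\theta L^2$. Now iterate. ∎

**3) Pointwise bounds for $S$ and $\Pi$.** *For $w\in\{S,\Pi\}$,*

$$|\nabla^aw|\lesssim N\quad(1\le a\le m-2),\qquad |\nabla^aw|\lesssim P^{-a/2}\quad(0\le a\le 2m-3).\tag{5.4}$$

*Proof.* We need only consider cells of type (ii). The mean value property on $B_x$ gives

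$$|\nabla^{k-1}v|\lesssim NP^{-(k-1+d)/2}=NP^{m+\frac12-(k-1)}.$$

Differentiate once by the interior estimate, and integrate repeatedly along $\omega$ using (5.2). This gives

$$|\nabla^jv|\lesssim N(1+P^{m+\frac12-j}),\qquad 2\le j\le k.$$

Also $|\nabla^aS|\lesssim P^{-a}$, because $S$ is bounded and harmonic. Use this for the factor with fewer derivatives in each term of $\nabla^{k-1}|S|^2$. We get

$$P^2\big|\Delta\nabla^{k-1}P\big|\lesssim NP^{m+\frac32-(k-1)}.$$

The interior estimate for Poisson's equation on $B_x$, together with $E_{k-1}\le N^2$, now gives $|\nabla^{k-1}P|\lesssim NP^{m+\frac12-(k-1)}$. Integrating along $\omega$, we obtain $|\nabla^jP|\lesssim N(1+P^{m+\frac12-j})$ for $3\le j<k$. These bounds imply (5.4). ∎

**4) Pointwise bounds for $\gamma$.** *We have*

$$|\gamma-\gamma_0|\lesssim N,\qquad |\nabla^a\gamma|\lesssim N\quad(1\le a\le m-2).\tag{5.5}$$

*In particular $|\gamma+2d|\lesssim\Theta+N$.*

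*Proof.* By (4.3) and (5.4),

$$\big|\Delta\big((\gamma-\gamma_0)P\big)\big|=|2\nabla\gamma_0\cdot\nabla P+P\Delta\gamma_0|\le CN(-\Delta P).$$

This inequality is invariant under spatial dilations, so it holds on all of $\Omega_t$. The maximum principle gives $|\gamma-\gamma_0|\le CN$.

Now let $u=(\gamma-\gamma_0(0))P$. It vanishes on the free boundary and is $O(N)$ on the cell. Its Laplacian $(\gamma_0-\gamma_0(0))\Delta P$ is $O(N)$ in $C^{m-2}$. By (5.4), $P$ and the boundary are bounded in $C^m$. Schauder estimates therefore give $u=O(N)$ in $C^{m-1}$ on a smaller cell. Division by the defining function $P$ costs one derivative. ∎

**5) Products.** *A monomial $Q=\prod\nabla^{a_i}w_i$ of order $j$, with $1\le j\le k-1$, satisfies*

$$\|Q\|_{j+1}\lesssim\max_{i:\,a_i\ge1}\|\nabla^{a_i}w_i\|_{a_i+1}.\tag{5.6}$$

*Proof.* If $\gamma$ carries at least $m-1$ derivatives, put that factor in $L^2$. Otherwise put a factor of highest order in $L^2$. Each remaining factor has order $a\le m+d+2\le2m-3$, and $a\le m-2$ if it involves $\gamma$. By (5.4) and (5.5), it is $O(P^{-a/2})$. The weights then add up as claimed. ∎

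By definition, $\|\nabla^aS\|_{a+1}\lesssim N$ for $1\le a\le k-2$, and $\|\nabla^a\Pi\|_{a+1}\lesssim N$ for $1\le a\le k-3$. For the next value of $a$, each of these norms is at most $E_k^{1/2}$.

**6) Weighted bounds for $\gamma$.** *We have*

$$\|\nabla^a\gamma\|_{a+1}\lesssim N\quad(1\le a\le k-2),\qquad \|\nabla^{k-1}\gamma\|_k^2\lesssim N(N+E_k^{1/2}).\tag{5.7}$$

*Proof.* Multiply (4.4) by $\chi^2$, where $\chi$ is a cutoff equal to $1$ on $\mathcal C_1$ and supported in $\mathcal C_2$. Integrate by parts. There are no boundary terms, and the left side becomes

$$-\int\chi^2P^{j+2}\big(2|\nabla\Gamma|^2+j|\operatorname{div}\Gamma|^2\big)+O\Big(\int\chi|\nabla\chi|P^{j+2}|\Gamma||\nabla\Gamma|\Big).$$

Hence

$$\|\nabla^{j+1}\gamma\|_{j+2}^2\lesssim\|\nabla^j\gamma\|_{j+1}\big(\|\nabla^j\gamma\|_{j+1}+\|H_j\|_{j+1}\big).$$

The case $a=1$ of (5.7) follows from (5.5). We proceed by induction. Estimate (5.6) gives $\|H_j\|_{j+1}\lesssim N$ for $j\le k-3$, and $\|H_{k-2}\|_{k-1}\lesssim N+E_k^{1/2}$. ∎

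Combining (5.6) and (5.7), we obtain

$$\|R_1\|_k+\|R_2\|_{k-1}+\|\nabla^{k-2}\Delta P\|_{k-1}\lesssim N,\qquad \|\operatorname{div}G\|_k\lesssim N+E_k^{1/2}.\tag{5.8}$$

Finally, for $\eta$ small, (4.1) and (5.5) give, in the original variables,

$$|tD_th|\le C_dh.\tag{5.9}$$

### 5.2. Closing the energy estimate

#### 5.2.1. Controlling $E_k$

Follow a particle $x_0(t)$ and put $h_0(t)=h(x_0(t),t)$. Fix a cutoff $0\le\chi_0\le1$, equal to $1$ on $B(0,r)$ and supported in $B(0,2r)$. Let $\chi=\chi_0((x-x_0)/h_0)$ on $\mathcal C_2(x_0)$, and $\chi=0$ on the rest of the fluid. Set

$$I(t)=t^{2k+2}h_0^{-d-2}\int\chi e_k\,dx .$$

The supremum of $I$ over all particles lies between $E_k$ and $C_dE_k$. We estimate $tI'$ in normalized variables, using (4.5).

A trace free symmetric matrix $M$ satisfies $|Mn|^2\le\frac{d-1}d|M|^2$ for every unit vector $n$. Hence

$$-\operatorname{tr}\big((I-d\,n\otimes n)M^2\big)\le(d-2)|M|^2 .$$

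Apply this to the first two indices of $V$, and to those of $G$ after removing the trace. We get

$$\begin{aligned}-V\cdot S\diamond V&\le(k+1)(d-2+\eta)|V|^2,\\ -G\cdot S\diamond G&\le k(d-2+\eta)|G|^2+C|G||\nabla^{k-2}\Delta P| .\end{aligned}$$

Since $\gamma\le-2d+C\eta$, the first line of (4.5) is at most

$$(-2k+C_d)e_k+CP^{k-1}|G||\nabla^{k-2}\Delta P|.$$

The contributions to $tI'$ are therefore bounded as follows.

- The term $(-2k+C_d)e_k$ and the factor $t^{2k+2}$ together give at most $(-2k+C_d)I$.
- By (5.9), differentiating $h_0$ and $\chi$ costs at most $C_dE_k$.
- The divergence term in (4.5) costs at most $C_dE_k$, because $P^k|V||G|\le P^{1/2}e_k$.
- We integrate the term containing $\nabla^{k-1}\gamma$ by parts. By (5.7) and (5.8), this term and all remaining ones are $O\big(N^{1/2}(N+E_k^{1/2})^{3/2}\big)$.

Young's inequality and (5.3) now give

$$tI'\le-2kI+C_dE_k+CL^2 .$$

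We fix $m$ so large that $2k-1\ge2C_d$ for this last constant $C_d$, and that Proposition 6.1 applies. Integrating the resulting inequality for $tI$, we get

$$tI(t)\le I(1)+\sup_{1\le t'\le t}\big(\tfrac12t'E_k(t')+Ct'L(t')^2\big).$$

Take the supremum over particles and times, and use (5.3). For every $T'\le T$,

$$\sup_{[1,T']}t\,(E_k+N^2)\lesssim E_k(1)+\sup_{[1,T']}tL^2 .\tag{5.10}$$

#### 5.2.2. Controlling $L$

We claim that, for $\eta$ small enough,

$$\sup_{[1,T]}tL^2\lesssim L(1)^2+E_k(1).\tag{5.11}$$

Suppose not. Then there are solutions, indexed by $\nu$, which satisfy (5.1) with $\eta_\nu\to0$ and for which

$$\max tL^2>\nu\big(L(1)^2+E_k(1)\big).$$

Let the maximum be attained at $t_\nu$.

By (4.2), (5.4), (5.5) and (5.9), applying $tD_t$ to $th\nabla S$ or to $t^2h\nabla\Pi$ gives $O(N)$. Together with (5.10), Gronwall's inequality yields $L(t)^2\le Ct^C(L(1)^2+E_k(1))$. Therefore $t_\nu\to\infty$.

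Dilate time so that $t_\nu$ becomes $1$, and let $\epsilon_\nu>0$ be the value of $L$ at that time. By (5.10),

$$N(t)\lesssim\epsilon_\nu t^{-1/2},\qquad 1/t_\nu\le t\le1.\tag{5.12}$$

Take a point where the supremum defining $L(1)$ is attained. If its cell is of type (ii), move it a small fixed multiple of $h$ in the direction $\omega$. By (5.4) and (5.12), we obtain a point at which

$$P\gtrsim h^2,\qquad h(|\nabla S|+|\nabla\Pi|)\ge\epsilon_\nu/2 .$$

Normalize at this point, and let the origin move with the particle through it.

We now pass to subsequences. By (4.1) and (5.5), the value of $(tS,t^2\Pi)$ at the origin converges, locally uniformly in $t\in(0,1]$, to a constant element of $\mathcal M$. Rotate so that $n=\mathbf e_d$. The values of $P$ and $\nabla P$ at the origin converge to solutions of

$$tc'=-2dc,\qquad tb'=-2db-t\nabla v_*\,b,\qquad c>0.$$

Thus the second order Taylor polynomial of $P$ converges to a function $P_*$ of the form (3.4). By Lemma 8.2, every compact subset of $\{P_*>0,\ 0<t\le1\}$ eventually lies in the fluid. On such a set, $P$, $\nabla P$, $\Pi$, $S$ and the relative velocity converge to their model values.

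Consider

$$f_\nu=\frac{\nabla S}{\epsilon_\nu},\qquad g_\nu=\frac{\nabla\Pi}{\epsilon_\nu},\qquad \mathcal R_\nu=\frac{(\gamma-\gamma(0,t))P}{\epsilon_\nu}.$$

By (5.4), (5.5), (5.12) and (4.2), the tensors $f_\nu,g_\nu$ are locally uniformly Lipschitz in $(x,t)$. They converge to a pair $(f,g)$ which is nonzero at $(0,1)$.

The functions $\mathcal R_\nu$ and their first three spatial derivatives are locally bounded, so they have weak-$*$ limits. By (5.5) and Lemma 8.2, the limit satisfies $|\mathcal R|\le CP_*$ whenever $|x|$ and $1/t$ are bounded.

Divide (4.2) by $\epsilon_\nu$ and pass to the limit. We obtain (6.1) below, while (5.4) and (5.12) give (6.2). Proposition 6.1 then yields $f=g=0$. This contradiction proves (5.11).

#### 5.2.3. Controlling $\Theta$

Along a particle, let $A=tS$, $B=t^2\Pi$ and $\tau=\log t$. By (4.1), (5.4) and (5.5),

$$A_\tau=A-A^2-B,\qquad B_\tau=(2+\gamma_0(A,B))B-AB-BA+O(N).\tag{5.13}$$

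The pair $(A,B)$ lies on the manifold $\{\operatorname{tr}A=0,\ \operatorname{tr}B=-|A|^2\}$. Taking traces shows that the system without the term $O(N)$ also preserves this manifold. Every point of $\mathcal M$ is an equilibrium of that system.

Near the point with $n=\mathbf e_d$, the entries other than $A_{dd}$ and $B_{dd}$ are coordinates on the manifold. For $i,j<d$, the linearized system acts on $(A_{ij},B_{ij})$ and on $(A_{id},B_{id})$ by the matrices

$$\begin{pmatrix}-1&-1\\0&-2d\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}d-1&-1\\ \kappa&-d\end{pmatrix}.$$

Their eigenvalues are $-1,-2d$ and $0,-1$. The kernel has dimension $d-1$, so it is exactly the tangent space of $\mathcal M$.

Consequently there is $\tau_0$ such that, near $\mathcal M$, the time $\tau_0$ map of the unforced system multiplies the distance to $\mathcal M$ by at most $e^{-3\tau_0/4}$. By Gronwall's inequality,

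$$\Theta(e^{\tau_0}t)\le e^{-3\tau_0/4}\Theta(t)+C\sup_{[t,e^{\tau_0}t]}N .$$

At intermediate times the same bound holds with a constant in place of $e^{-3\tau_0/4}$. By (5.10) and (5.11), we have $N\lesssim(\mathcal E(1)/t)^{1/2}$. Iteration gives the same bound for $\Theta$. This proves Theorem 5.1. ∎

## 6. Ancient solutions of the linearized equation

In this section $D_t$, $S$, $\Pi$ and $h$ refer to a model flow (3.4), on the nonempty region $\{P_*>0,\ 0<t\le1\}$.

**Proposition 6.1.** *Let $m$ be sufficiently large in terms of $d$. Let $f,g$ be locally Lipschitz tensors of rank three, with $f$ trace free and with $f$ and $\nabla f$ symmetric. Suppose that*

$$\begin{aligned}D_tf+S\diamond f&=-g,\\ D_tg+S\diamond g&=-\tfrac{2d}tg+\nabla^3\mathcal R-\nabla P_*\cdot\nabla f-\Pi\diamond f,\end{aligned}\tag{6.1}$$

*where $\nabla^3\mathcal R$ is locally bounded and $\mathcal R/P_*$ is bounded whenever $|x|$ and $1/t$ are. Suppose also that*

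$$h^{a+1}\big(t|\nabla^af|+t^2|\nabla^ag|\big)\le Ct^{-1/2},\qquad 0\le a\le m-3 .\tag{6.2}$$

*Then $f=g=0$.*

*Proof.* **Step 1: a potential.** The region $\{P_*(\cdot,t)>0\}$ is convex. Hence $f=\nabla^3\phi$, where $\phi$ and its first two derivatives vanish at a chosen interior particle. Since $f$ is trace free, $\phi$ is harmonic.

The field $v_*$ is linear and $P_*$ is quadratic, so

$$(D_t+S\diamond)\nabla^3=\nabla^3D_t,\qquad \nabla P_*\cdot\nabla f+\Pi\diamond f=\nabla^3(\nabla P_*\cdot\nabla\phi).$$

Thus (6.1) says that $g=-\nabla^3D_t\phi$ and

$$t^2D_t^2\phi+2d\,tD_t\phi-t^2\nabla P_*\cdot\nabla\phi=Q-t^2\mathcal R,\tag{6.3}$$

where $Q(\cdot,t)$ is a polynomial of degree at most two. Integrate along particle paths and let the paths approach the boundary. This shows that (6.3) holds on the boundary with $\mathcal R=0$.

**Step 2: coordinates.** Translate along a particle path, rotate $x'$ and dilate. We may then assume that $p_*(\xi)$ is $\frac\kappa2(1-\xi_d^2)$ or $\frac\kappa2(4\xi_1-\xi_d^2)$.

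Put $\mu=t^{-d}\ge1$ and $\tau=\log t$. We use coordinates $y=(y_1,y'')\in\mathbb R^{d-1}$ and $\sigma\in[-1,1]$.

*The slab.* Let $x=(ty,t\mu\sigma)$. Then

$$P_*=\tfrac\kappa2\mu^2(1-\sigma^2),\qquad h\approx t\mu .$$

Set $\mathbf A=\mu^2I$.

*The parabolic cylinder.* Let

$$x_1+ix_d=t(y_1+i\mu\sigma)^2+t\mu^2,\qquad (x_2,\dots,x_{d-1})=ty''.$$

This is a branched double cover of the region, and

$$P_*=2\kappa\mu^2(1-\sigma^2)(y_1^2+\mu^2),\qquad h\approx t\mu(y_1^2+\mu^2)^{1/2}.$$

Set $\mathbf A=\mu^2\operatorname{diag}\big(1,\,4(y_1^2+\mu^2\sigma^2)I_{d-2}\big)$.

In both cases, boundary particles keep their coordinate $y$. On $\sigma=\pm1$ we therefore have $tD_t=\partial_\tau$, and the formulas for $P_*$ give $-t^2\nabla P_*\cdot\nabla=\kappa\sigma\partial_\sigma$. So $U=\phi$ solves

$$\begin{aligned}U_{\sigma\sigma}+\operatorname{div}_y(\mathbf A\nabla_yU)&=0&&\text{for }|\sigma|<1,\\ U_{\tau\tau}+(2d-1)U_\tau+\kappa\sigma U_\sigma&=Q&&\text{for }\sigma=\pm1 .\end{aligned}\tag{6.4}$$

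Here $Q$ has degree at most four in $y$, and $-4d\mathbf A\le\mathbf A_\tau\le0$.

**Step 3: vanishing of high derivatives.** Let $j=m-3\ge5$. Let $U=\partial_y^j\phi$ be a derivative of order $j$ which solves (6.4) with $Q=0$. We claim that $U$ is constant in space.

Write $|\nabla_{\mathbf A}U|^2=U_\sigma^2+\mathbf A\nabla_yU\cdot\nabla_yU$. Let $W=\varrho^{-2d-4}$, where in the two cases

$$\varrho^2=\Lambda^2+\mu^{-2}|y|^2,\qquad \varrho^4=\Lambda^4+\mu^{-4}(y_1^4+|y''|^2).$$

For $\Lambda=\Lambda(d)$ large, $|\nabla_{\mathbf A}W|\le W$. Also $W_\tau\le0$. Define

$$J=\frac1\kappa\sum_{\sigma=\pm1}\int WU_\tau^2\,dy+\iint W|\nabla_{\mathbf A}U|^2\,dy\,d\sigma .$$

The map $(y,\sigma)\mapsto x$ is at most quadratic. Its first and second derivatives with respect to $\mu\partial_y$ and $\partial_\sigma$ are $O(h)$, and $|\nabla_{\mathbf A}x|\lesssim h$. In the interior, $\partial_\tau$ equals $tD_t$ for the slab and $tD_t-2dt\mu^2(1-\sigma^2)\partial_{x_1}$ for the cylinder. Since $j\ge5$, only derivatives of $\phi$ and $D_t\phi$ of order at least three occur in the chain rule. Hence (6.2) gives

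$$|\nabla_{\mathbf A}U|+|U_\tau|+|\nabla_{\mathbf A}U_\tau|\lesssim\mu^{-j}t^{-3/2}h^2\lesssim\mu^{4-j}\varrho^2 .$$

This justifies the integrations by parts below, and it shows that

$$J\lesssim\mu^{2d+8-2j}.\tag{6.5}$$

Using (6.4), $W_\tau\le0$ and $\mathbf A_\tau\le0$, we find

$$J_\tau\le-2\iint U_\tau\,\mathbf A\nabla_yW\cdot\nabla_yU\le2\iint W|U_\tau||\nabla_{\mathbf A}U| .$$

To bound $U_\tau$ in the interior, differentiate the first equation of (6.4) in $\tau$ and test it against $W(1-\sigma^2)U_\tau$. This gives

$$\begin{aligned}\iint W\big(U_\tau^2+(1-\sigma^2)|\nabla_{\mathbf A}U_\tau|^2\big)\le{}&\sum_{\sigma=\pm1}\int WU_\tau^2+\iint W(1-\sigma^2)|U_\tau||\nabla_{\mathbf A}U_\tau|\\&+4d\iint W(1-\sigma^2)|\nabla_{\mathbf A}U|\big(|U_\tau|+|\nabla_{\mathbf A}U_\tau|\big).\end{aligned}$$

By Young's inequality, $\iint WU_\tau^2\le C_dJ$. Hence $J_\tau\le C_dJ$, with a constant independent of $j$. So $t^{-C_d}J$ is nonincreasing. If $m$ is large, it tends to zero as $t\to0$ by (6.5). Thus $J=0$, which proves the claim.

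**Step 4: the slab.** Here Step 3 applies to all $y$-derivatives of order $j$. So $f$ is a polynomial in $y$. It is bounded in $y$, hence independent of $y$. Since $\nabla f$ is symmetric and trace free, $f$ is constant in space.

Modulo polynomials of degree two, which only change $Q$, we can therefore write

$$\phi=q_3(y)-\tfrac12\mu^2\sigma^2\Delta q_3+\sigma q_2(y)-\tfrac16\mu^2\sigma^3\Delta q_2,$$

with $q_i$ homogeneous of degree $i$ and depending on $t$. In the boundary condition, take the part even in $\sigma$ and cubic in $y$, and the part odd in $\sigma$ and quadratic in $y$. The polynomial $Q$ contributes to neither, so

$$\big(\partial_\tau^2+(2d-1)\partial_\tau\big)q_3=0,\qquad\big(\partial_\tau^2+(2d-1)\partial_\tau+\kappa\big)q_2=0 .$$

The coefficients of $q_3$ are thus combinations of $1$ and $t^{1-2d}$. Those of $q_2$ are combinations of $t^{-d}$ and $t^{1-d}$. But (6.2) shows that they are $O(t^{d+1/2})$ and $O(t^{1/2})$ respectively as $t\to0$. Hence they vanish, and $f=0$.

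**Step 5: the parabolic cylinder.** Step 3 applies to the derivatives in $y''$. As before, $f$ is independent of $y''$. By the symmetry of $\nabla f$, every component of $f$ with an index in $\{2,\dots,d-1\}$ is constant in space. These components vanish, because $f\to0$ as $x_1\to\infty$ by (6.2). Hence $\phi$ is independent of $y''$.

Now $\partial_{y_1}^j\phi$ also solves (6.4) with $Q=0$, and Step 3 shows that $\phi$ is a polynomial in $y_1$. Being harmonic, it is the real part of a polynomial in $y_1+i\mu\sigma$. It is even in this variable, so $\phi$ is a polynomial in $x$. Since $f\to0$ as $x_1\to\infty$, we get $f=0$.

In both cases, $g=0$ follows from (6.1). ∎

## 7. Proof of Theorem 3.1 and the corollaries

*Proof of Theorem 3.1.* Put $\epsilon=\mathcal E(1)^{1/2}$. Theorem 5.1 gives (3.1) on the maximal interval of existence. By (5.5), $|t\gamma+2d|\lesssim\epsilon t^{-1/2}$. Integrating $D_tP=\gamma P$ gives (3.3).

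By (5.13), the $\tau$-derivative of $(tS,t^2\Pi)$ along a particle is $O(\epsilon t^{-1/2})$. Hence each particle has a unit vector $n$, independent of time, such that

$$tS=I-d\,n\otimes n+O(\epsilon t^{-1/2}),\qquad t^2\Pi=-\kappa\,n\otimes n+O(\epsilon t^{-1/2}).\tag{7.1}$$

The flow therefore multiplies lengths of curves by factors between $ct^{1-d}$ and $Ct$. This gives the upper bound in (3.2).

Fix $t_1\ge1$, and let $F$ be $t_1/t$ times the differential of the flow from time $t_1$ to time $t$. It solves $tF_t=(tS-I)F$ with $F(t_1)=I$. By (7.1) and Duhamel's formula,

$$\begin{aligned}F&=I-\big(1-(t_1/t)^d\big)n\otimes n+O(\epsilon)\\&=I+\frac{1-(t_1/t)^d}\kappa\,t_1^2\nabla^2P(\cdot,t_1)+O(\epsilon).\end{aligned}\tag{7.2}$$

Consider two distinct particles. Let $\delta(t)$ be their Euclidean distance, $D(t)$ their distance within the fluid, and $H(t)$ the larger of their values of $h$. Integrate (7.2) along a shortest path at time $t_1$. Since $t^2|\nabla P|\le h$ and $\kappa\ge2$,

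$$\frac{t_1}t\,\delta(t)\ge\delta(t_1)-H(t_1)-C\epsilon D(t_1).$$

For small $\epsilon$, we conclude:

$$\text{if }\delta\ge2H\text{ and }D\le2K\delta\text{ at time }t_1,\text{ then }\delta(t)\ge\tfrac14\delta(t_1)\text{ for }t\ge t_1.\tag{7.3}$$

If $\delta(1)\ge2H(1)$, this proves the lower bound in (3.2) for the pair. Otherwise $D(1)\le2KH(1)$, and Lemma 8.2 improves this to $D(1)<3H(1)$.

As long as $D\le3H$, we have $D\le2\delta$. This follows from Lemma 8.1 if $D<rH$, and from the bound $D\le\delta+C\epsilon H$ of Lemma 8.2 otherwise. During this period, therefore, $\delta(t)\gtrsim t^{1-d}\delta(1)$. If there is a first time $t_1$ with $D=3H$, then $\delta\ge2H$ at that time by Lemma 8.2, and (7.3) applies afterwards. This proves (3.2).

We can now apply Theorem 2.1. On a bounded time interval, (5.9) bounds $h$ above and below. On the boundary $|\nabla P|=h/t^2$, so the Taylor coefficient is bounded below. The principal curvatures are at most $|\Pi|/|\nabla P|$, and $v$ and $\nabla v$ are bounded. By (3.2), $\Omega_t$ is $Ct^d$-chord-arc. A ball of small fixed radius centered on the boundary therefore meets the fluid only inside one cell, where the boundary is a graph of bounded curvature. Hence the solution is global.

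Finally take $t_1=1$, so that $F=\nabla X/t$. By (7.1), $(I-n\otimes n)F$ converges and $n^TF\to0$, uniformly in $\xi$. By (7.2), the limit of $F$ has rank $d-1$. The mean of $X/t$ converges because momentum is conserved. Thus $X/t$ converges in $C^1$. ∎

*Proof of Corollary 3.2.* We treat together the smooth domains

$$\Omega=\{y+zn(y):y\in\Sigma,\ q>0\},\qquad q=\epsilon^2\psi(y)-z^2,$$

where $\psi=\rho$, or $\psi=\rho^2-\theta$ with $\theta>0$ small. All constants below are independent of $\epsilon$ and $\theta$.

These domains are $K$-chord-arc for a fixed $K$. Indeed, near $\partial\Sigma$ they are convex in charts having $\rho$ and $z$ among the coordinates. Elsewhere they are slabs in the coordinates $(y,z/\sqrt\psi)$. Distant points can be joined through $\Sigma$ by paths of bounded length.

Let $\ell=(q+|\nabla q|^2)^{1/2}$, so that $0<\ell\lesssim\epsilon$. Write $u=\mathcal O(\epsilon)$ if $\ell^j|\nabla^ju|\le C_j\epsilon$ for all $j\ge0$. Then $\nabla^2q=-2n\otimes n+\mathcal O(\epsilon)$. Lemma 8.1 applies with $q$ and $\ell$ in place of $P$ and $h$, and the boundaries of the rescaled cells are uniformly smooth.

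Suppose that $u$ vanishes on $\partial\Omega$ and that $\Delta u=\mathcal O(\epsilon)$. The maximum principle gives $|u|\lesssim\epsilon q$. Schauder estimates in each cell then give $|\nabla u|\lesssim\epsilon\ell$ and $\nabla^2u=\mathcal O(\epsilon)$.

The initial velocity is $x+\nabla w$, where $\Delta w=-d$ and $w=0$ on $\partial\Omega$. Taking $u=w-\frac d2q$, we find

$$S=I-d\,n\otimes n+\mathcal O(\epsilon),\qquad |S|^2=\kappa+\mathcal O(\epsilon).$$

Taking next $u=P-\frac\kappa2q$, we find

$$P\approx q,\qquad h\approx\ell,\qquad \Pi=-\kappa\,n\otimes n+\mathcal O(\epsilon).$$

Hence $\mathcal E(1)\lesssim\epsilon^2$. With $\psi=\rho$, this proves part 1.

For part 2, fix $\epsilon$ and let $\theta\to0$. The domains increase to $\Omega^{\epsilon,2}$. The functions $w$ increase and satisfy $0\le w\lesssim q$, so they converge to the solution of the limiting Dirichlet problem.

The corresponding global solutions satisfy (3.1)–(3.3) and (5.9) uniformly in $\theta$. A subsequence of the flow maps therefore converges locally uniformly to a map $X$ satisfying (3.2), which extends to the closure of $\Omega^{\epsilon,2}$. By (3.2), compact subsets of $X(\Omega^{\epsilon,2},t)$ eventually lie in the approximating domains. Interior elliptic estimates give convergence of $v$ and $P$ there to a solution of (1.1), with the stated bounds on $\nabla v$ and $\nabla^2P$. The limit satisfies (3.3), so $P=0$ on the boundary.

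Finally, (5.9) gives $h(X(\xi,t),t)\lesssim t^{C}\ell(\xi)$, and $\ell$ vanishes on $\partial\Sigma$ when $\theta=0$. So $\nabla P=0$ on the crest. Hopf's lemma then excludes an interior tangent ball. ∎

*Proof of Corollary 3.3.* The quantity $\sum(a_i')^2$ is conserved, and each $a_i'$ is strictly increasing. After relabeling, $a_i'$ therefore has a positive limit for every $i<d$. Thus $ta_i'/a_i\to1$ and $a_d/a_i\to0$ for $i<d$.

We have $\operatorname{tr}S=0$, and $\Pi=-\beta\operatorname{diag}(a_i^{-2})$ has trace $-|S|^2$. It follows that $\Theta(t)\to0$. Also $L=E_k=0$, and the domain is convex.

Choose $t_0$ so that $\mathcal E(t_0)<\epsilon_0(d,2)$. By Theorem 2.1, nearby solutions exist up to time $t_0$, where they are $2$-chord-arc and satisfy the same inequality. Dilate time so that $t_0$ becomes $1$, and apply Theorem 3.1. ∎

## 8. Appendix

In both lemmas, the solution is normalized at an arbitrary point of $\overline\Omega_t$.

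**Lemma 8.1.** *There is $r=r(d)>0$ with the following property. If $|\nabla^2P|\le\kappa+1$, then $\frac12\le h\le2$ on $\mathcal C_{10}$, and one of the following holds.*

*(i) $\mathcal C_{10}=B(0,10r)$, and $P\ge\frac12$ on it.*

*(ii) There is a unit vector $\omega$ with $\omega\cdot\nabla P\ge\frac14$ on $\mathcal C_{10}$. The cell is either $B(0,10r)$, or the part of this ball on and above a graph over $\omega^\perp$ of slope at most $\frac1{10}$.*

*Moreover $\operatorname{dist}_\Omega(x,x')\le2|x-x'|$ on $\mathcal C_{10}$, and $\mathcal C_9$ is covered by $C_d$ cells $\mathcal C_1(x)$ with $x\in\mathcal C_9$.*

*Proof.* We use only that $P$ is a defining function with bounded Hessian. Along paths of length $O(r)$ from $0$, both $P$ and $\nabla P$ change by $O(r)$.

If $|\nabla P(0)|\le\frac12$, then $P(0)\ge\frac34$ and (i) holds. Otherwise let $\omega$ be the direction of $\nabla P(0)$. If the ball does not meet $\partial\Omega$, then (ii) holds.

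If it does, start from the nearest boundary point. By the implicit function theorem, the boundary continues from there as a graph of slope $O(r)$ over a disc of radius $30r$. The vertical segments of length $30r$ above this graph lie in the fluid, since $P$ increases along them. This gives (ii). The remaining assertions follow from this description. ∎

**Lemma 8.2.** *Let $R\ge1$, and suppose that $\Theta+L\le\eta$ with $\eta$ small in terms of $R$. Let $n$ correspond to a point of $\mathcal M$ nearest to $(S,\Pi)(0)$, and put*

$$P_*=P(0)+\nabla P(0)\cdot x-\tfrac\kappa2(n\cdot x)^2.$$

*If $\operatorname{dist}_\Omega(x,0)\le R$, then*

$$\begin{gathered}h(x)\ge c_R,\qquad \operatorname{dist}_\Omega(x,0)\le|x|+C_R\eta,\\ |S(x)-S(0)|+\sum_{j=0}^2|\nabla^j(P-P_*)(x)|\le C_R\eta .\end{gathered}$$

*Conversely, if $|x|\le R$ and $P_*(x)\ge C_R\eta$, then $x\in\Omega$ and $\operatorname{dist}_\Omega(x,0)\le R+1$.*

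*Proof.* Let $b'$ be the part of $\nabla P(0)$ orthogonal to $n$. Then $|\nabla P_*|\ge|b'|$, and

$$|\nabla P_*|^2+2\kappa P_*=|\nabla P(0)|^2+2\kappa P(0)+2\kappa\,b'\cdot x\ge1-2\kappa|b'||x| .$$

Use the first inequality if $|b'|\ge1/(4\kappa(R+2))$, and the second otherwise. It follows that $h\ge c_R$ at every point of $\overline\Omega$ with $|x|\le R+2$ where $(P,\nabla P)$ is close enough to $(P_*,\nabla P_*)$.

We also have $|\nabla S|+|\nabla^3P|\le\eta/h$. A continuity argument along paths of length at most $R+2$ now gives the bounds on $h$, $S$ and $P-P_*$. Say that $|P-P_*|\le C_1\eta$ on such paths.

Let $\operatorname{dist}_\Omega(x,0)\le R$. If $P(x)<3C_1\eta$, then $|\nabla P(x)|\ge c_R/2$. So in every case, a segment of length $O_R(\eta)$ in $\overline\Omega$ leads from $x$ to a point $\tilde x$ with $P_*(\tilde x)\ge2C_1\eta$. Let $\tilde0$ be such a point for $x=0$.

Consider the segment from $\tilde0$ to any point of $B(0,R+1)$ where $P_*\ge2C_1\eta$. By concavity, $P_*\ge2C_1\eta$ on the whole segment. The segment cannot meet $\partial\Omega$, since at the first such point we would have $P\ge C_1\eta>0$. This proves both assertions about distances. ∎
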